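\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Definition}{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{The non-optimality of quantum stabilizer codes of distance $4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that nonadditive quantum codes of distance $4$ exceed all stabilizer
codes in dimension by a power of the length, and so encode an unbounded number
of additional qubits. We determine the optimal redundancy at distance $4$
asymptotically, in every local dimension, and bound the amount of
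non-stabilizer structure needed to approach it.
\end{abstract}

\section{Introduction}
\label{introsection}

When a set of parameters has been excluded for stabilizer codes, as
$[[13,5,4]]$ was in~\cite{BMP}, it remains to ask whether a more general
quantum code could have those parameters. It has been known since
1997~\cite{RHSS} that nonadditive codes can be somewhat larger than stabilizer
codes. In all cases known to us where an advantage has been proved, it amounts
to less than one qubit (or one qudit). We show that it is unbounded:

\begin{Theorem}
\label{maintheorem}
For every sufficiently large $n$ there is a quantum code of length $n$ and
distance $4$ which encodes at least $0.088\log_2n$ more qubits than any
stabilizer code of length $n$ and distance $4.$
\end{Theorem}

In particular there are infinitely many pairs $(n,k)$ for which an
$((n,2^k,4))$-code exists and an $[[n,k,4]]$-stabilizer code does not. The order
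$\log n$ is best possible, since the quantum Gilbert--Varshamov bound provides
stabilizer codes of distance $4$ with $n-k=O(\log n).$
We work in arbitrary local dimension $q\geq 2.$

\begin{Definition}[see~\cite{KL}]
\label{codedef}
An $((n,K,d))_q$-code is a subspace $\cQ$ of $(\CC^q)^{\otimes n}$ of dimension
$K>0$ whose orthogonal projection $P$ has the following property: $PEP$ is a
scalar multiple of $P$ for every operator $E$ acting on fewer than $d$ tensor
factors. Its {\bf redundancy} is $n-\log_qK.$ The least redundancy of such a
code is denoted by $r_q(n,d).$
\end{Definition}

Thus ``distance $d$'' means distance at least $d,$ and purity is not assumed.
\par
If $q$ is a power of the prime $p,$ let $R=\F_q$ and
$\chi(a)=\exp(2\pi i\Tr(a)/p),$ where $\Tr$ is the trace to $\F_p.$ Otherwise
let $R=\Z/q\Z$ and $\chi(a)=\exp(2\pi ia/q).$ Index the standard basis of
$(\CC^q)^{\otimes n}$ by $R^n.$ For $v=(a,b)\in V=R^n\times R^n$ define
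$$W(v)\ket{z}=\chi(b\cdot z)\ket{z+a}.$$
The support of $v$ is the set of $i$ with $(a_i,b_i)\neq(0,0),$ and the weight
of $v$ is the size of its support. The $W(v)$ form an orthogonal basis of the
space of operators, and it suffices to check Definition~\ref{codedef} for those
of weight less than $d.$ For prime powers $q$ we regard $V$ as a symplectic
space over $\F_p$ with the form
$\langle(a,b),(a',b')\rangle=\Tr(b\cdot a'-b'\cdot a).$ The operators $W(v)$ and
$W(v')$ commute if and only if $\langle v,v'\rangle=0.$

\begin{Definition}[see~\cite{CRSS,KKKS,GR1}]
\label{stabdef}
Let $q$ be a power of $p$ and $S$ a self-orthogonal $\F_p$-subspace of $V.$
A {\bf stabilizer code} is a joint eigenspace of the $W(v),\ v\in S.$
An {\bf $M$-fold union code} is a direct sum of $M$ joint eigenspaces belonging
to the same $S.$
\end{Definition}

For a prime $p$ put
$$\theta_p=\min_{0<z\leq1}\frac{1+z+\dots+z^{p-1}}{z^{(p-1)/3}},\qquad
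\kappa_p=\frac{\log p}{\log\theta_p}.$$
The function being minimized exceeds $1,$ and at $z=1$ it has value $p$ and
positive derivative. Hence $1<\theta_p<p$ and $\kappa_p>1.$ We have
$\theta_2=3/2^{2/3}$ and $\kappa_2=1.08897\ldots$ Theorem~\ref{maintheorem}
follows from the binary case of the next result. Implied constants may depend
on $q.$

\begin{Theorem}
\label{redundancytheorem}
\begin{enumerate}
\item
For every integer $q\geq2,$
$$r_q(n,4)=\log_qn+O(\sqrt{\log n}),\qquad
r_q(n,5)=2\log_qn+O(\sqrt{\log n}).$$
\item
If $q$ is a power of $p,$ every stabilizer code of length $n$ and distance $4$
has redundancy at least $\kappa_p\log_qn-O(1).$
\end{enumerate}
\end{Theorem}

For every prime power $q$ the best codes of distance $4$ are therefore larger
than the best stabilizer codes by a factor of at least $n^{\kappa_p-1-o(1)}.$
\par
Our last result measures how far from a stabilizer code one has to go.
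An {\bf encoder} of a binary code $\cQ$ of dimension $2^k$ is a unitary circuit
on $n+a$ qubits, for some $a\geq0,$ which maps
$(\CC^2)^{\otimes k}\otimes\ket{0}^{\otimes(n-k+a)}$ onto
$\cQ\otimes\ket{0}^{\otimes a}.$ Its gates act on at most three qubits each.

\begin{Theorem}
\label{structuretheorem}
Let $q$ be a prime power.
\begin{enumerate}
\item
For each $\epsilon>0$ there is $\alpha$ such that for all large $n$ there is an
$M$-fold union code of length $n$ and distance $4$ with $M\leq n^{\alpha}$ and
redundancy at most $(1+\epsilon)\log_qn.$ For $q=2$ it has an encoder consisting
of Clifford gates and $O_{\epsilon}(\log n)$ Toffoli gates.
\item
For each $\alpha\geq0$ there is $c>0$ such that for all large $n$ every $M$-fold
union code of length $n$ and distance $4$ with $M\leq n^{\alpha}$ has redundancy
at least $(1+c)\log_qn.$
\item
Every encoder of an $((n,2^k,4))_2$-code contains at least
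$\frac16(\kappa_2\log_2n-(n-k))-O(1)$ non-Clifford gates.
\end{enumerate}
\end{Theorem}

So polynomially many eigenspaces suffice to beat all stabilizer codes by a power
of $n,$ but never to reach the optimal coefficient $1.$ For each fixed
coefficient strictly between $1$ and $\kappa_2$ the least number of non-Clifford
gates has order $\log n.$
\par
Nonadditive codes which provably beat stabilizer codes were found for distance
$2$ in~\cite{RHSS,SSW} and for distance $3$ in~\cite{YCLO,YCO,GSSSZ}. The
quantum Goethals--Preparata codes~\cite{GR2} of distance $8$ encode three qubits
more than the stabilizer codes known at the time, but they were not shown to beat
all stabilizer codes.
\par
The closest earlier work is classical. Yekhanin~\cite{Yekhanin} recently showed
that nonlinear codes of distance $4$ beat $\F_q$-linear codes for $q>2,$ by
playing Behrend's construction~\cite{Behrend} against the cap set
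bound~\cite{CLP,EG}. Theorem~\ref{maintheorem} is the quantum counterpart, and
the idea of this comparison is his. Two obstacles have to be removed. Stabilizer
codes are merely additive and may be impure, and a nonlinear code over $q^2$
symbols does not by itself define a quantum code. For the first we use the
polynomial method in the manner of the bound on tri-colored sum-free
sets~\cite{BCCGNSU}, in an unbalanced form which covers union codes as well. For
the second we pass to a larger alphabet and use the generalized concatenation of
Grassl, Shor, Smith, Smolin and Zeng~\cite{GSSSZ}. The upper bound on $r_q(n,5)$
depends on the main theorem of~\cite{Yekhanin}. Everything else is proved here
from standard facts.
\par
The results are asymptotic. Our estimates gain a full qubit for all
$n\geq2^{25000},$ and they do not decide whether a $((13,32,4))_2$-code exists.
The leading coefficient of $r_q(n,d)$ for $d\geq6$ is left open.

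\section{The purity of long codes}
\label{puresection}

In Sections~\ref{puresection} to~\ref{excludesection}, $q$ is a power of $p$ and
$\cQ$ is an $((n,K,4))_q$-code with projection $P.$ We first attach a geometry
to $\cQ,$ whether or not it is additive.

\begin{Definition}
\label{rankdef}
Let $L(\cQ)$ be the $\F_p$-span of those $v\in V$ for which
$\tr(W(v)^{\dagger}P)\neq0.$ Its dimension is the {\bf Pauli rank} of $\cQ.$
\end{Definition}

The projection $P$ is a linear combination of the $W(v)$ with $v\in L(\cQ).$
For a union code belonging to $S$ we have $L(\cQ)\subseteq S.$
\par
Fix a subspace $L\supseteq L(\cQ)$ of $V$ with basis $g_1,\dots,g_D.$ Let
$G=\F_p^D$ and define the syndrome map
$$\sigma:V\longrightarrow G,\qquad
\sigma(e)=(\langle e,g_1\rangle,\dots,\langle e,g_D\rangle).$$
For a binary stabilizer code and $L=S,$ the images of the $n$ coordinate
sections are the codelines of~\cite{BMP}. In that language the next statement
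says that all but $3D$ of the codelines form a set of strength $3.$

\begin{Proposition}
\label{pureprop}
There is a set $I$ of at least $n-3D$ coordinates such that $\sigma(e)\neq0$ for
every nonzero $e\in V$ of weight at most $3$ with support in $I.$
\end{Proposition}
\begin{proof}
Call $e$ short if it has weight at most $3$ and $\sigma(e)=0.$ If $e$ is short,
then $W(e)$ commutes with $P,$ so $W(e)P=PW(e)P=\lambda P$ for a scalar
$\lambda.$ As $W(e)$ is invertible, $\lambda\neq0.$ It follows that
$\tr(W(e)^{\dagger}P)=\overline{\lambda}K\neq0,$ and so $e\in L.$
\par
The span of the short words therefore has a basis consisting of at most $D$ short
words. Their supports cover at most $3D$ coordinates, and these contain the
support of every short word. Let $I$ consist of the other coordinates.
\end{proof}

For stabilizer codes the device of discarding the coordinates met by short words
goes back to Gottesman~\cite{Gottesman}.

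\section{The structure of the proof}
\label{structuresection}

For each $i\in I$ choose linearly independent vectors $u_i,w_i\in V$ with support
$\{i\},$ and put $v_i=u_i+w_i.$ If $i,j,k\in I$ are not all equal, then one of
these indices occurs exactly once. Hence
\begin{equation}
\label{triangle}
u_i+w_k-v_j=0\quad\Longleftrightarrow\quad i=j=k.
\end{equation}
A code of distance $4$ has to tell the $|I|$ trivial triples from all the others.
We show in Section~\ref{strengthsection} that this costs an additional power of
$n$ when the checks take their values in a small vector space over $\F_p.$ When
the checks are sums of integers, convexity does the same job at almost no
additional cost. Section~\ref{constructionsection} turns such checks into quantum
codes.

\begin{Definition}
\label{separateddef}
A nonempty set $T\subseteq G$ is {\bf separated} if $s+\sigma(e)\neq s'$ for all
$s,s'\in T$ and all nonzero $e$ of weight at most $3$ with support in $I.$
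\end{Definition}

\begin{Proposition}
\label{separatedprop}
The set $\{0\}$ is separated. If $\cQ$ is an $M$-fold union code belonging to $S$
and $L=S,$ then there is a separated set of size $M,$ and $q^n/K=p^D/M.$
\end{Proposition}
\begin{proof}
The first statement is Proposition~\ref{pureprop}. In the second case there are
$p^D$ joint eigenspaces, all of the same dimension, and they can be written as
$\cQ_s,\ s\in G,$ in such a way that $W(e)\cQ_s=\cQ_{s+\sigma(e)}$
(see~\cite{CRSS,KKKS}). Let $\cQ=\bigoplus_{s\in T}\cQ_s.$ Assume
$s+\sigma(e)=s'$ with $s,s',e$ as in Definition~\ref{separateddef}. By
Proposition~\ref{pureprop} we have $s\neq s'.$ Then $PW(e)P$ maps $\cQ_s$ onto
$\cQ_{s'},$ so it is not a multiple of $P.$ This contradicts
Definition~\ref{codedef}.
\end{proof}

\section{Sets of strength $3$}
\label{strengthsection}

Every function $G\to\F_p$ is given by a unique polynomial in $D$ variables with
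all exponents at most $p-1.$ There are $p^D$ monomials of this kind, and their
largest degree is $\Delta=(p-1)D.$ For real $h$ let $\mu(h)$ be the number of
those whose degree is at most $h.$ The following is an adaptation of the argument
of~\cite{CLP,EG}.

\begin{Proposition}
\label{polynomialprop}
Let $N=|I|\geq1$ and let $\ell$ be the least integer with $\mu(\ell)>N/2.$ Then
every separated set $T$ satisfies
$$N\,|T|\leq4\,\mu\Bigl(\frac{\Delta-\ell}{2}\Bigr).$$
\end{Proposition}
\begin{proof}
Let $Z=\{\sigma(w_k):k\in I\}.$ By Proposition~\ref{pureprop} these are $N$
different points. In particular $N\leq p^D,$ so $\ell$ exists and
$0\leq\ell\leq\Delta.$
\par
Replacing each exponent $j$ by $p-1-j$ shows that exactly $\mu(\ell-1)\leq N/2$
monomials have degree greater than $\Delta-\ell.$ The functions which vanish
outside $Z$ form a space of dimension $N.$ Those among them of degree at most
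$\Delta-\ell$ therefore form a space of dimension at least $N/2.$ A linear code
of dimension $m$ contains a word of weight at least $m,$ since one may prescribe
the entries on an information set. We obtain a function $f$ of degree at most
$\Delta-\ell$ which vanishes outside $Z$ and is nonzero in at least $N/2$ points
of $Z.$
\par
Consider the square matrix with rows and columns indexed by $T\times I$ whose
entry in row $(s,i)$ and column $(s',j)$ is
$$f(y-x),\qquad\mbox{where }x=s+\sigma(u_i),\quad y=s'+\sigma(v_j).$$
If this entry is nonzero, then $y-x=\sigma(w_k)$ for some $k\in I,$ that is
$s+\sigma(u_i+w_k-v_j)=s'.$ As $T$ is separated, (\ref{triangle}) gives $i=j=k$
and then $s=s'.$ The matrix is therefore diagonal. Its entry at $(s,i)$ is
$f(\sigma(w_i)),$ so its rank is at least $N|T|/2.$
\par
Now expand $f(y-x)$ as a polynomial in $x$ and $y.$ All exponents are at most
$p-1,$ and each monomial has degree at most $(\Delta-\ell)/2$ in $x$ or in $y.$
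Collecting terms according to this factor of small degree writes $f(y-x)$ as a
sum of at most $2\mu((\Delta-\ell)/2)$ products of a function of $x$ and a
function of $y.$ This number is an upper bound on the rank.
\end{proof}

We shall estimate $\mu$ by the inequality
\begin{equation}
\label{chernoff}
\mu(h)\leq z^{-h}(1+z+\dots+z^{p-1})^D\qquad(0<z\leq1).
\end{equation}
It holds because each monomial counted on the left contributes at least $1$ to
the expansion of the right side. In particular $\mu(\Delta/3)\leq\theta_p^D.$

\section{Excluding stabilizer structure}
\label{excludesection}

\begin{Proposition}
\label{rankprop}
We have $n\leq3D+4\theta_p^D.$ In particular the Pauli rank of a code of distance
$4$ is at least $\kappa_p\log_pn-O(1).$
\end{Proposition}
\begin{proof}
We may assume $N=|I|\geq1.$ Apply Proposition~\ref{polynomialprop} to $T=\{0\}.$
If $\ell\leq\Delta/3,$ then $N<2\mu(\ell)\leq2\mu(\Delta/3).$ Otherwise
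$(\Delta-\ell)/2<\Delta/3$ and $N\leq4\mu(\Delta/3).$ In both cases
$n-3D\leq N\leq4\theta_p^D.$ As $\theta_p>1$ we have $n=O(\theta_p^D).$ The second
statement is the case $L=L(\cQ).$
\end{proof}

This proposition can also be read off from Proposition~\ref{pureprop}
and~\cite{BCCGNSU}, since the triples $(\sigma(u_i),-\sigma(v_i),\sigma(w_i))$
form a tri-colored sum-free set.

\begin{proof}[Proof of Theorem~\ref{redundancytheorem}, part 2]
Take $L=S.$ The redundancy of the stabilizer code is $D\log_qp,$ and
Proposition~\ref{rankprop} gives $D\geq\kappa_p\log_pn-O(1).$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{structuretheorem}, part 2]
Take $L=S.$ We have to show $p^D/M\geq n^{1+c},$ and may assume $p^D/M\leq n^2.$
Then $D\leq\beta\ln n$ with $\beta=(\alpha+2)/\ln p,$ and so $N\geq n/2$ for
large $n.$
\par
Choose $z\in(0,1)$ with $(1-z)^{-\beta}\leq\exp(1/2).$ By (\ref{chernoff}),
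$$n/4<\mu(\ell)\leq z^{-\ell}(1-z)^{-D}\leq z^{-\ell}\sqrt n.$$
For large $n$ this gives $\ell\geq\gamma\ln n,$ where $\gamma=1/(3\ln(1/z)).$
\par
The degree of a uniformly chosen monomial is a sum of $D$ independent random
variables with values in $[0,p-1],$ and its mean is $\Delta/2.$ Hoeffding's
inequality yields
$$p^{-D}\mu\Bigl(\frac{\Delta-\ell}{2}\Bigr)\leq
\exp\Bigl(-\frac{\ell^2}{2(p-1)^2D}\Bigr)\leq n^{-c'},\qquad
c'=\frac{\gamma^2}{2(p-1)^2\beta}.$$
Propositions~\ref{separatedprop} and~\ref{polynomialprop} now show
$p^D/M\geq n^{1+c'}/8.$ We can take $c=\min(1,c'/2).$
\end{proof}

The next argument follows the Pauli rank through a circuit, much as the
stabilizer nullity of a state is followed in~\cite{BCHK}.

\begin{proof}[Proof of Theorem~\ref{structuretheorem}, part 3]
The input space of the encoder has Pauli rank $n-k+a.$ Conjugation by a Clifford
gate permutes the $W(v),$ up to scalars, according to an invertible linear map of
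$V.$ It preserves the Pauli rank. Conjugation by an arbitrary gate on three
qubits maps $W(v)$ to a linear combination of operators $W(v+e),$ where $e$ has
its support in those qubits. It increases the Pauli rank by at most $6.$
\par
The Pauli rank of $\cQ\otimes\ket{0}^{\otimes a}$ exceeds that of $\cQ$ by $a.$
If there are $\tau$ non-Clifford gates, $\cQ$ therefore has Pauli rank at most
$n-k+6\tau.$ Now apply Proposition~\ref{rankprop}.
\end{proof}

\section{The nonadditive codes}
\label{constructionsection}

In this section $q\geq2$ is an arbitrary integer. Let $\Gamma$ be the adjacency
matrix of a graph on $\nu$ vertices, and let $g(z)=\sum z_iz_j,$ where the sum is
over the edges $\{i,j\}.$ The graph states (see~\cite{SW})
$$\psi_x=q^{-\nu/2}\sum_{z\in R^{\nu}}\chi(g(z)+x\cdot z)\ket{z},\qquad
x\in R^{\nu},$$
form an orthonormal basis of $(\CC^q)^{\otimes\nu}.$ From
$g(z-a)=g(z)-z\cdot\Gamma a+g(a)$ we obtain
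\begin{equation}
\label{action}
W(a,b)\,\psi_x=\chi\bigl(g(a)-(x+b)\cdot a\bigr)\,\psi_{x+b-\Gamma a}.
\end{equation}
The following observation is standard.

\begin{Lemma}
\label{girthlemma}
Assume the graph has minimum degree at least $d-1$ and no cycle of length $3$ or
$4.$ Then $b-\Gamma a\neq0$ for every nonzero $(a,b)$ of weight less than $d.$
\end{Lemma}
\begin{proof}
Let $b=\Gamma a$ and $(a,b)\neq0.$ Then the support $J$ of $a$ is nonempty. Fix
$i\in J.$ For each $j\in J\setminus\{i\},$ at most one neighbour of $i$ is equal
or adjacent to $j.$ So at least $d-|J|$ neighbours $k$ of $i$ lie outside $J$ and
have no neighbour in $J$ other than $i.$ Each of them has $b_k=a_i\neq0.$ The
weight of $(a,b)$ is therefore at least $d.$
\end{proof}

For $d=4$ we use the Petersen graph, with $\nu=10.$ For $d=5$ we use the
incidence graph of $PG(2,3),$ with $\nu=26.$ The next statement is the
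construction of~\cite{GSSSZ} with one-dimensional inner subcodes. The resulting
codes are codeword stabilized in the sense of~\cite{CSSZ}.

\begin{Proposition}
\label{transferprop}
Let the graph be as in Lemma~\ref{girthlemma}, and let $\cC$ be any classical code
of length $N$ and distance $d$ over the alphabet $R^{\nu}.$ Then for every
$n\geq\nu N$ there is an $((n,|\cC|,d))_q$-code.
\end{Proposition}
\begin{proof}
Let first $n=\nu N,$ and let $\cQ$ be spanned by the orthonormal vectors
$$\Psi_x=\psi_{x_1}\otimes\dots\otimes\psi_{x_N},\qquad x=(x_1,\dots,x_N)\in\cC.$$
Let $e\neq0$ have weight less than $d.$ By (\ref{action}) and
Lemma~\ref{girthlemma}, $W(e)\Psi_x$ is a multiple of $\Psi_{x'},$ where $x'$
differs from $x$ in precisely those blocks which meet the support of $e.$ There
are between $1$ and $d-1$ such blocks, so $x'\notin\cC.$ Hence $PW(e)P=0.$
\par
For larger $n$ append factors in the state $\ket{0}.$ This preserves the
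condition of Definition~\ref{codedef}.
\end{proof}

The alphabet of $\cC$ is large, but it does not grow with $N.$ The following
variant of the construction in~\cite[Section 2]{Yekhanin}, which rests on
Behrend's idea~\cite{Behrend}, shows that its size affects only the error term.

\begin{Lemma}
\label{behrendlemma}
Let $A,N\geq2$ and $m=\lceil\sqrt{\log_2N}\,\rceil.$ Over an alphabet of size $A$
there is a code of length $N$ and distance $4$ with at least
$$\frac{A^N}{3m\,(2A)^{m+2}\,4^m\,N}$$
words.
\end{Lemma}
\begin{proof}
Let the alphabet be $\{0,\dots,A-1\}.$ Put $h=\lceil N^{1/m}\rceil$ and choose
different points $y_1,\dots,y_N\in\{0,\dots,h-1\}^m.$ Sort the words $x$
according to the values of
$$\sum_ix_i\bmod3A,\qquad\sum_ix_iy_i\bmod Ah,\qquad
\sum_ix_i\|y_i\|^2\bmod Amh^2,$$
where the second sum is reduced coordinatewise and the norm is Euclidean. There
are at most $3mA^{m+2}h^{m+2}$ classes. As $h\leq2N^{1/m}$ and $N^{1/m}\leq2^m,$
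this is at most the denominator in the statement. It remains to show that each
class has distance $4.$
\par
Assume two different words of one class differ in at most three positions, and
let $\delta$ be their difference as an integer vector. Since
$|\sum\delta_i|<3A,$ we have $\sum\delta_i=0.$ After changing the sign of
$\delta$ and renumbering, we may assume that $\delta$ has its support in
$\{1,2,3\},$ with
$$\delta_2>0,\qquad\delta_3\geq0,\qquad\delta_2+\delta_3=-\delta_1<A.$$
(If the support has size $2,$ omit the terms with index $3.$) Each coordinate of
$\sum\delta_iy_i=\delta_2(y_2-y_1)+\delta_3(y_3-y_1)$ has absolute value less
than $Ah,$ so this vector is zero. In the same way
$|\sum\delta_i\|y_i\|^2|<Amh^2,$ so this sum is zero as well. Consequently
$$\sum_i\delta_i\|y_i-y_1\|^2=\sum_i\delta_i\|y_i\|^2
-2y_1\cdot\sum_i\delta_iy_i+\|y_1\|^2\sum_i\delta_i=0.$$
The left side is at least $\delta_2\|y_2-y_1\|^2>0,$ a contradiction.
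\end{proof}

\section{A product construction}
\label{productsection}

The codes just obtained apply integer checks to the whole word. We now prove
part 1 of Theorem~\ref{structuretheorem} by applying such checks only to
$O(\log n)$ linear syndromes of bounded length. This is a nonlinear version of
the product construction for caps (see~\cite{Mukhopadhyay}).
\par
Let $q$ be a prime power, $H=\F_q^{10}$ and $A=|H|.$ Fix $\epsilon>0.$ Take the
code of Lemma~\ref{behrendlemma} of length $B$ over $H.$ Pass to a largest subcode
on which the sum of the entries is constant, and translate it so that this sum is
$0.$ Then delete words until the size is a power of $q.$ If $B$ is large enough
in terms of $q$ and $\epsilon,$ the resulting code $\cB\subseteq H^B$ has
distance $4$ and
\begin{equation}
\label{gadget}
|\cB|\geq A^{B-1}B^{-1-\epsilon/2}.
\end{equation}
We fix $B$ and $\cB,$ and number the entries of its words by $0,\dots,B-1.$
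\par
Let $N=\lfloor n/10\rfloor$ and $m=\lceil\log_BN\rceil.$ For large $n$ we can
choose a set $J\subseteq\{0,\dots,B-1\}^m$ of size $N$ containing the $1+m(B-1)$
points which have at most one nonzero coordinate. We call these the axis points.
For $x\in H^J$ and $1\leq j\leq m$ define $\Sigma_j(x)\in H^B$ by
$$\Sigma_j(x)_l=\sum_{i\in J,\ i_j=l}x_i\qquad(0\leq l<B),$$
and put
$$\cC=\{x\in H^J:\Sigma_j(x)\in\cB\mbox{ for }j=1,\dots,m\}.$$

\begin{Lemma}
\label{productlemma}
The code $\cC$ has distance $4.$ Let $\cB'\subseteq H^{B-1}$ arise from $\cB$ by
deleting the entry with number $0.$ Then an invertible $\F_q$-linear map carries
$\cC$ onto
$$\{0\}\times(\cB')^m\times H^{N-1-m(B-1)}.$$
\end{Lemma}
\begin{proof}
Let $x,x'\in\cC$ differ in one, two or three positions. There are $j$ and $l$
such that exactly one of those positions $i$ has $i_j=l.$ Indeed, this is clear
for one position, and otherwise we choose a coordinate $j$ in which the positions
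do not all agree. Then $\Sigma_j(x)$ and $\Sigma_j(x')$ are different words of
$\cB$ at distance at most $3,$ which is impossible.
\par
Take as new coordinates the total sum $\sum_ix_i,$ the $\Sigma_j(x)_l$ with
$l\neq0,$ and the $x_i$ where $i$ is not an axis point. The sum $\Sigma_j(x)_l$
with $l\neq0$ involves exactly one axis point, namely $l$ times the $j$-th unit
vector. The origin occurs only in the total sum. The change of coordinates is
therefore triangular and invertible. The entries of each $\Sigma_j(x)$ add up to
the total sum, and the words of $\cB$ have sum $0.$ This gives the stated form
of $\cC.$
\end{proof}

Let $\cQ$ be the code obtained from $\cC$ and the Petersen graph by
Proposition~\ref{transferprop}. Its dimension is a power of $q.$ By
(\ref{gadget}) and $B^m<BN,$
$$\dim\cQ=A^{N-1-m(B-1)}|\cB|^m\geq A^{N-1}(BN)^{-1-\epsilon/2}.$$
For large $n$ its redundancy is therefore at most $(1+\epsilon)\log_qn.$
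\par
The code $\cC$ is a union of $M=|\cB|^m\leq A^{Bm}$ cosets of the linear code
$\cC_0$ defined by $\Sigma_1=\dots=\Sigma_m=0,$ and $A^{Bm}\leq n^{\alpha}$ for a
constant $\alpha.$ Let $\Gamma$ now be the adjacency matrix of $N$ disjoint
Petersen graphs, and put
$$S=\{(a,\Gamma a):a\in\cC_0^{\perp}\},$$
where the dual refers to the dot product on $\F_q^{10N}.$ As $\Gamma$ is
symmetric, $S$ is self-orthogonal. By (\ref{action}), $\Psi_x$ is an eigenvector
of $W(a,\Gamma a),$ and the eigenvalue is $\chi(-x\cdot a)$ times a factor
independent of $x.$ The joint eigenspaces of $S$ are thus spanned by the $\Psi_x$
with $x$ in a coset of $\cC_0.$ We add to $S$ the vectors $(0,b)$ supported on
the appended factors, and see that $\cQ$ is an $M$-fold union code.
\par
Finally let $q=2$ and $|\cB|=2^{k_0}.$ Fix a permutation of $\F_2^{10(B-1)}$ which
maps $\F_2^{k_0}\times\{0\}$ onto $\cB'.$ Like every permutation of bit strings,
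it can be carried out by NOT, CNOT and Toffoli gates, with auxiliary bits that
are returned to $0.$ The number of these gates does not depend on $n.$ The encoder
first applies $m$ copies of this permutation. It then undoes the change of
coordinates of Lemma~\ref{productlemma} by CNOT gates. At the end it maps
$\ket{x}$ to $\Psi_x,$ by a Hadamard gate on each vertex and a controlled-$Z$
gate on each edge. Only the first step needs non-Clifford gates, and it uses
$O_{\epsilon}(\log n)$ Toffoli gates. Theorem~\ref{structuretheorem} is proved.

\section{Completing the proof}
\label{endsection}

We still need a lower bound on the redundancy of arbitrary codes, impure ones
included. The quantum Hamming bound has been established in this generality
(see~\cite{ZC1,ZC2} and the references there). A weak form suffices for us, and
we include a short proof.

\begin{Lemma}
\label{hamminglemma}
Fix $q\geq2$ and $t\geq1.$ For large $n,$ every $((n,K,2t+1))_q$-code satisfies
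$$K\binom{\lceil n/3\rceil}{t}\leq q^n.$$
\end{Lemma}
\begin{proof}
We may assume $K\geq q^n/n^t.$ The set $\Omega=\{z\in R^n:P\ket{z}\neq0\}$ has at
least $K$ elements. By averaging there are two-element sets $R_i\subseteq R$ such
that $R_1\times\dots\times R_n$ contains at least $2^n/n^t$ points of $\Omega.$
For large $n$ this exceeds $\sum_{j<n/3}\binom nj.$ By the Sauer--Shelah
lemma~\cite{Sauer} there is a set $I$ of $\lceil n/3\rceil$ coordinates such that
every element of $\prod_{i\in I}R_i$ is the restriction of a point of $\Omega.$
\par
Fix $\rho_i\in R_i.$ For each $t$-subset $J\subseteq I$ let $E_J$ be the
projection onto the span of those $\ket{z}$ which satisfy $z_i=\rho_i$ for all
$i\in J.$ Assume the diagonal operator $E=\sum\lambda_JE_J$ satisfies $EP=0.$ Then
its diagonal entries vanish on $\Omega.$ Evaluating at a point $z\in\Omega$ with
$\{i\in I:z_i=\rho_i\}=J$ shows $\lambda_J=0.$
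\par
The equation $PE^{\dagger}FP=c(E,F)P$ therefore defines a positive definite
Hermitian form $c$ on the span of the $E_J,$ and this span has dimension
$\binom{|I|}{t}.$ The members of an orthonormal basis map $\cQ$ isometrically
onto pairwise orthogonal subspaces. Comparing dimensions gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{redundancytheorem}, part 1]
Lemma~\ref{hamminglemma} with $t=1$ and $t=2$ gives the lower bounds. For $d=4$
apply Proposition~\ref{transferprop} to the code of Lemma~\ref{behrendlemma},
with $A=q^{10}$ and $N=\lfloor n/10\rfloor.$ As $A^N\geq q^{n-9},$ the redundancy
is at most $\log_qn+O(\sqrt{\log n}).$
\par
For $d=5$ we use the following result~\cite[Theorem 1.1]{Yekhanin}. For fixed
$A\geq2$ and $d\geq4$ and all large $N,$ there is a code of length $N$ and
distance $d$ over an alphabet of size $A$ with at least
$A^NN^{-(d-3)}\exp(-O(\sqrt{\log N}))$ words. Apply
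Proposition~\ref{transferprop} with $A=q^{26}$ and $N=\lfloor n/26\rfloor.$
\end{proof}

Let now $q=2$ and $\lambda=\log_2n.$ Use the code of distance $4$ just
constructed, and pass to a subspace whose dimension is the largest possible power
of $2.$ With $m\leq\sqrt{\lambda}+1$ as in Lemma~\ref{behrendlemma}, we obtain an
$((n,2^k,4))_2$-code such that
$$n-k\leq\lambda+13m+\log_2(3m)+29.$$
On the other hand, let an $[[n,k',4]]$-stabilizer code be given. For
$\lambda\geq25000$ we have $n-k'\geq\kappa_2(\lambda-3).$ This is clear if
$n-k'>n/6,$ and otherwise Proposition~\ref{rankprop} gives
$n/2\leq4\theta_2^{n-k'}.$ Hence
$$k-k'\geq(\kappa_2-1)\lambda-13m-\log_2(3m)-33.$$
The right side exceeds $1$ for all $\lambda\geq25000.$ Since
$\kappa_2-1>0.0889,$ it exceeds $0.088\lambda$ when $\lambda$ is large enough.
Theorem~\ref{maintheorem} follows.

\end{document}
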